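\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\df}{\textbf}
\newcommand{\fl}{\operatorname{fill}}
\newcommand{\MFI}{\textsc{Fill-In}}
\let\doendproof\endproof
\renewcommand\endproof{~\hfill\qed\doendproof}

\begin{document}

\title{Minimum Fill-In:\\ Crossing Formulas and Sublinear Approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Choosing a pivot order is a basic step in solving sparse linear systems. In graph terms, this is the \emph{minimum fill-in} problem: Given a graph with $n$ vertices, make it chordal by adding the minimum number $k$ of edges. Since 1998, the best known approximation ratio for general graphs has been $O(k)$, which in terms of $n$ gives only $O(n)$. Whether these linear bounds can be beaten has remained open.

We beat both with deterministic polynomial-time algorithms: (i) We obtain the ratio $\tilde O(k^{5/6})$. (ii) We obtain the ratio $\tilde O(n^{5/8})$. The algorithms are built on 2SAT formulas for crossing chords, which resemble the crossing formulas for metro lines.
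\end{abstract}

\section{Introduction}

Gaussian elimination on a sparse symmetric matrix turns some zero entries into nonzeros. These entries have to be stored and processed, and their number depends on the order of the pivots. If the nonzero pattern is read as a graph, then a best order corresponds to a smallest set of edges whose addition makes the graph chordal~\cite{rtl76}. Chordal completions are also used in probabilistic inference, database theory, and semidefinite programming. Nevertheless, little is known about approximating the number of added edges.

\paragraph{Problem Definitions.}
The input is a simple graph $G=(V,E)$ with $n\ge4$ vertices. A \df{hole} is an induced cycle of length at least four, and a graph without holes is \df{chordal}. A \df{triangulation} of $G$ is a chordal supergraph on $V$. Its additional edges are \df{fill edges}, and their number is its \df{cost}. We denote the minimum cost by $\fl(G)$.

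\begin{problem}[\MFI]
Given a graph $G$, find a triangulation of cost $k=\fl(G)$.
\end{problem}

For $C\subseteq V$, let $N(C)$ be the set of vertices outside $C$ with a neighbor in $C$, and let $N[C]=C\cup N(C)$. A vertex is not a non-neighbor of itself. Let $\nu(C)$ be the number of non-edges inside $C$, and let $\nu(G)=\nu(V)$. Let $\gamma(G)$ be the number of vertices outside a maximum clique. The notation $\tilde O$ hides polylogarithmic factors. We use four standard facts; see~\cite{golumbic,rtl76}.
\begin{enumerate}
\item[(c1)] Chordality is preserved by deleting a vertex, by adding a vertex adjacent to all others, and by gluing two chordal graphs along a clique.
\item[(c2)] Every nonempty chordal graph has a \df{simplicial} vertex, that is, a vertex whose neighbors form a clique.
\item[(c3)] A graph is chordal if and only if it has a \df{model}: a tree $T$ and subtrees $T_v$ such that $u$ and $v$ are adjacent exactly if $T_u$ and $T_v$ share a node. The subtrees of a clique have a common node. For a connected vertex set $C$, the union $T(C)=\bigcup_{v\in C}T_v$ is a subtree.
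\item[(c4)] Fix a vertex order, and join $u$ and $v$ whenever they are connected by a path whose inner vertices precede both. The result is a triangulation.
\end{enumerate}

\paragraph{Previous Work.}
Yannakakis~\cite{yannakakis81} proved that \MFI{} is NP-hard. Agrawal, Klein, and Ravi~\cite{akr93} approximated the \emph{total} number $|E|+k$ of edges within $O(\sqrt d\log^4 n)$ on graphs of maximum degree $d$. Such a guarantee says little about $k$ when $|E|$ is large.

Natanzon, Shamir, and Sharan~\cite{nss00} gave the first approximation of $k$ itself. Building on the parameterized algorithm of Kaplan, Shamir, and Tarjan~\cite{kst99}, they compute a triangulation of cost at most $8k^2$; they also have a better bound for small degrees. As no triangulation costs more than $n^2/2$, their ratio is $O(n)$. To our knowledge, neither a ratio $o(k)$ nor a ratio $O(n^{1-\varepsilon})$ was known for general graphs. On the negative side, there is no PTAS unless $\mathrm P=\mathrm{NP}$~\cite{cs20}, and no constant ratio under the Small Set Expansion conjecture~\cite{wapl14}.

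In graph drawing, Fink and Pupyrev~\cite{fp13} approximated the number of crossings between metro lines by reducing a layout to binary decisions. Every possible crossing is described by 2SAT clauses, its \emph{crossing formula}. If the clause graph is almost bipartite, a best assignment is found by a maximum flow.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}
\hline
measure & result & reference\\
\hline\hline
hardness & no PTAS & \cite{cs20}\\
hardness & no constant ratio, assuming Small Set Expansion & \cite{wapl14}\\
\hline
ratio in $k$ & $8k$ & \cite{nss00}\\
ratio in $k$ & $O(k^{5/6}\log^{4/3}(k+1))$ & Thm.~\ref{thm:k}\\
\hline
ratio in $n$ & $O(n)$ & \cite{nss00}\\
ratio in $n$ & $O(n^{5/8}\log^{7/4}n)$ & Thm.~\ref{thm:n}\\
\hline
cost & $O(n^{4/3}k^{1/3}\log^{4/3}n)$ & Thm.~\ref{thm:dense}\\
\hline
\end{tabular}
\smallskip
\caption{Approximability of \MFI{} on general graphs.}
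\label{tab:res}
\end{table}

\paragraph{Our Results.}
We show that \MFI{} has approximation ratios that are sublinear, by a polynomial factor, both in $k$ and in $n$; see Table~\ref{tab:res}. We do not reach a polylogarithmic ratio.

We borrow the language of crossing formulas from Fink and Pupyrev and use it for crossing chords. If a hole is drawn on a circle, then every triangulation contains a given chord or some chord that crosses it. In Section~\ref{sec:formulas} we derive two 2SAT formulas from this. The first is bipartite and is solved by a maximum flow. It reduces the input to $O(k)$ vertices, and we prove that the optimum grows only to $O(k^{3/2})$. The second lets us turn almost all of a dense vertex set into a clique while the optimum barely grows. This makes a divide-and-conquer algorithm possible (Section~\ref{sec:split}). In Section~\ref{sec:approx} we combine the two parts.

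Several other ingredients are borrowed. Forced fill edges and the confinement of all holes to $O(k)$ vertices appear in~\cite{kst99,nss00}. Completing the neighborhoods of the components of $G-N[v]$ is the triangulation step of Berry et~al.~\cite{berry06}. Cao and Sandeep~\cite{cs20} related fill edges to vertex covers for their lower bounds. Separators made of a clique and a few further vertices were used for chordal vertex deletion~\cite{almsz20,jp18}. We find ours with spreading constraints~\cite{enrs00} and region growing~\cite{gvy96}. The main new ingredients are the two bounds on the growth of the optimum, Theorem~\ref{thm:core} and Lemma~\ref{lem:clique}.

\section{The Crossing Formulas}
\label{sec:formulas}

\subsection{A Bipartite Formula}

We introduce a variable $x_{ab}$ for each non-edge $ab$, meaning that $ab$ is a fill edge. We also introduce a variable $y_v$ for each vertex $v$, meaning that some fill edge ends at $v$. If $a,v,b$ are consecutive on a hole, then the chords crossing $ab$ are those ending at $v$, and we create the clause
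\begin{equation}
(x_{ab}\vee y_v).\tag{f1}
\end{equation}
This clause exists exactly if $ab$ is a non-edge inside $N(C)$ for some component $C$ of $G-N[v]$. So we can list all clauses in polynomial time.

Every triangulation $H$ satisfies (f1). Otherwise, take a shortest $a$--$b$ path in $H$ among the vertices of the hole other than $v$; together with $v$ it is a hole of $H$. Thus there is a satisfying assignment with at most $3k$ true variables. Each clause pairs an $x$-variable with a $y$-variable. Minimizing the number of true variables is therefore a bipartite vertex cover problem, which a maximum flow solves.

The assignment found may select edges that no optimal triangulation uses. To bound the damage, we need a simple property of chordal graphs.

\begin{lemma}\label{lem:cover}
In a chordal graph with at most $t$ non-edges, all but at most $3\sqrt t$ vertices form a clique.
\end{lemma}
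\begin{proof}
Delete the at most $2\sqrt t$ vertices with more than $\sqrt t$ non-neighbors. If any vertex remains, choose a simplicial one and delete its non-neighbors.
\end{proof}

\begin{theorem}\label{thm:core}
Given $G$ with $\fl(G)=k$, we can compute in polynomial time a graph $G'$ with at most $6k$ vertices and $\fl(G')=O(k^{3/2})$. From a triangulation of $G'$ of cost $f$ we can compute in polynomial time one of $G$ of cost at most $f+3k$.
\end{theorem}
\begin{proof}
Take a satisfying assignment with the fewest true variables. Let $A$ consist of the vertices occurring in the index of a true variable, and call all other vertices \df{clean}. Let $R$ be the set of non-edges $ab$ that have a clause $(x_{ab}\vee y_z)$ with $z$ clean. We call $z$ and the corresponding hole a \df{witness} of $ab$. All these variables $x_{ab}$ are true. Hence $|R|\le3k$, $|A|\le6k$, and the edges of $R$ have both ends in $A$. Let $G^+=G+R$ and $G'=G^+[A]$. Neighborhoods refer to $G$ unless stated otherwise.

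\emph{No hole of $G^+$ contains a clean vertex.}
Let $z$ be clean and let $C$ be a component of $G-N[z]$. Then $N(C)$ is a clique of $G^+$. Suppose that some $ab\in R$ has $a\in C$ and $b\notin N[C]$, and let $z'$ be its witness. Both $a$--$b$ paths on the witness hole have an inner vertex in $N(C)$. So $N(C)$ contains $z'$ and a non-neighbor $w$ of $z'$. But then $z'w\in R$, although $z'$ is clean. It follows that $G^+-N[z]$ has the same components as $G-N[z]$, with the same neighborhoods. These are cliques of $G^+$, so no hole passes through $z$.

\emph{A decomposition.}
We construct a tree decomposition of $G^+$ in which every \df{adhesion}, that is, intersection of two adjacent bags, is a clique of $G^+$. Start with the single bag $V$. Suppose that a clean vertex $z$ of a bag $B$ has a non-neighbor in $B$. Let $C$ be a component of $G^+[B]-N[z]$, and let $S$ be its neighborhood in $G^+[B]$. As $z$ is on no hole, $S$ is a clique. Replace $B$ by the adjacent bags $C\cup S$ and $B\setminus C$. Every old adhesion at $B$ is a clique and thus lies in one of the two, to which we attach the corresponding neighbor.

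A non-edge of $G^+$ lies in at most one bag, and each step separates the ends of at least one non-edge. So the process stops after at most $n^2$ steps. Then every clean vertex is adjacent to all other vertices of each bag containing it. Given a triangulation of $G'$, we add to $G^+$ those of its fill edges that lie inside a bag. By (c1), each bag becomes chordal, and so does the whole graph. This proves the second statement.

\emph{The optimum of $G'$.}
By (c1), $\fl(G')\le\fl(G^+)\le\sum_B\fl(G^+[B])$. Root the decomposition, and fix a model of an optimal triangulation $H$ of $G$. We treat every bag $B$ separately, each time starting from this model.

Let $S_0$ be the adhesion between $B$ and its parent, with $S_0=\emptyset$ at the root. Let $C_1,\dots,C_m$ be the components of $G-B$, and let $S_j=N(C_j)$. Each $C_j$ lies beyond one tree edge at $B$, and the adhesion of this edge contains $S_j$. So $S_j$ is a clique of $G^+$.

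Every $ab\in R$ inside $B$ lies inside some $S_j$ with $j\ge1$. Indeed, if its witness $z$ is outside $B$, take the component of $z$. Otherwise, the vertices of the witness hole other than $a,z,b$ are outside $B$, since they are not adjacent to $z$; take their component.

For $j\ge1$, let $t_j$ count the edges of $R$ that lie inside $S_j$ but inside none of $S_0,\dots,S_{j-1}$. Let $t_B=\sum_{j\ge1}t_j$. An edge is counted only in the topmost bag containing it, so $\sum_Bt_B\le|R|$.

We now enlarge subtrees of vertices of $B$ so that $S_0,S_1,\dots,S_m$ become cliques in turn. By Lemma~\ref{lem:cover}, there is a set $Y_0\subseteq S_0$ with $|Y_0|\le3\sqrt{|R|}$ such that $S_0\setminus Y_0$ is a clique of $H$. For $u\in Y_0$, replace $T_u$ by $T$. When we reach $S_j$, it has at most $t_j$ non-edges in the current model. So it is a clique apart from a set $Y_j$ with $|Y_j|\le3\sqrt{t_j}$. For $u\in Y_j$, replace $T_u$ by $T_u\cup T(C_j)$. Since $T(C_j)$ meets the subtree of every vertex of $S_j$, we get subtrees again, and $S_j$ becomes a clique.

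The final model gives a triangulation of $G^+[B]$. Each of its fill edges $uv$ has one of four types, which we count over all bags.
\begin{enumerate}
\item It is a fill edge of $H$. There are at most $k$ of these.
\item We have $u\in Y_0$. Then $v\in(A\cap B)\setminus S_0$, so $B$ is the topmost bag containing $v$. This gives at most $3\sqrt{|R|}\cdot|A|$ edges.
\item We have $u\in Y_j$ with $j\ge1$, and the original $T_v$ meets $T_c$ for some $c\in C_j$. The adhesion at $B$ in the direction of $C_j$ is a clique containing $u$, so it does not contain $v$. Hence $vc$ is a fill edge of $H$, and among the bags containing $v$, the bag $B$ is the nearest to those containing $c$. The ordered pair $(v,c)$ thus determines $B$ and $j$. This gives at most $2k\cdot3\sqrt{|R|}$ edges.
\item We have $u\in Y_i$ and $v\in Y_j$ with $1\le i<j$, and $T(C_i)$ meets $T(C_j)$. Then a fill edge of $H$ joins $C_i$ and $C_j$, so a bag has at most $k$ such pairs $i,j$. By the Cauchy--Schwarz inequality, the sum of $9\sqrt{t_it_j}$ over these pairs is at most $9\sqrt k\,t_B$. This gives at most $9\sqrt k\,|R|$ edges.
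\end{enumerate}
All four bounds are $O(k^{3/2})$.
\end{proof}

Completing $G'$ to a clique gives cost $O(k^2)$, as in~\cite{nss00}. To do better, we must exploit that $\fl(G')$ is much smaller than $k^2$.

\subsection{A Formula for Four-Cycles}

An induced cycle $a,b,c,d$ has just two chords, and they cross. So every triangulation satisfies the clause
\begin{equation}
(x_{ac}\vee x_{bd}).\tag{f2}
\end{equation}
For an integer $\tau\ge1$, we call a graph \df{$\tau$-reduced} if every variable occurs in at most $\tau^2$ clauses (f2). We \df{reduce} a graph by repeatedly adding an edge whose variable occurs more often, and updating the formula. If $\fl(G)\le\tau^2$, such an edge belongs to every optimal triangulation, so each addition lowers the optimum by one. This is the high-degree rule for vertex cover~\cite{bg93}.

Completing a set to a clique can be harmful even if only one edge is missing, since this edge may close a long hole. In a reduced graph, we can avoid this by giving up a few vertices. Let $G_K$ denote $G$ with the set $K$ completed to a clique. Given a triangulation of cost at most $\tau^2$, we call a vertex \df{heavy} if it has more than $\tau$ fill edges, and \df{light} otherwise. At most $2\tau$ vertices are heavy.

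\begin{lemma}\label{lem:clique}
Let $G$ be $\tau$-reduced with $\fl(G)\le\tau^2$, let $P\subseteq V$ with $\nu(P)\le\tau^2$, and let $0<\delta\le1$. In polynomial time, we can find $K\subseteq P$ such that
\[
|P\setminus K|\le24\tau/\delta
\quad\text{and}\quad
\nu(K)+\fl(G_K)\le\fl(G)+3\delta\tau^2 .
\]
\end{lemma}
\begin{proof}
Take a maximal set $M$ of pairwise disjoint non-edges inside $P$. If $|M|<12\tau$, we remove their ends from $P$. The rest is already a clique, and we are done.

Otherwise, let $Z$ be the set of vertices of $G$ with at most $3\tau$ non-neighbors in $P$. For a non-edge $zz'$ inside $Z$, all but at most $6\tau$ vertices of $P$ are adjacent to both $z$ and $z'$. Hence $(x_{ab}\vee x_{zz'})$ is a clause for at least $|M|/2$ of the pairs $ab\in M$. These pairs occur in at most $|M|\tau^2$ clauses in total, so $\nu(Z)\le2\tau^2$.

Let $K$ consist of the vertices of $P$ with at most $\delta\tau$ non-neighbors in $P$ and at most $\delta\tau$ non-neighbors in $Z$. A vertex satisfying the first condition lies in $Z$. Therefore
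\[
|P\setminus K|\le\frac{2\nu(P)+2\nu(Z)}{\delta\tau}\le\frac{6\tau}\delta .
\]

Fix a model of an optimal triangulation $H$. If $K$ is a clique of $H$, we are done. Otherwise, let $T^*$ be a minimal subtree of $T$ that meets $T_u$ for every $u\in K$. It has at least two nodes.

We claim that every light vertex $z$ whose subtree meets $T^*$ belongs to $Z$. The subtree $T_z$ meets the path $\pi$ between two distinct leaves $\ell,\ell'$ of $T^*$. By minimality, there are $u,u'\in K$ such that $T_u$ meets $T^*$ only in $\ell$, and $T_{u'}$ meets $T^*$ only in $\ell'$. Neither subtree contains an edge of $\pi$, while every connected subgraph of $T$ containing both contains $\pi$. Thus $u$ and $u'$ are non-adjacent, and the subtree of each common neighbor contains $\pi$. So every non-neighbor of $z$ in $P$ is a non-neighbor of $u$, or a non-neighbor of $u'$, or is joined to $z$ by a fill edge. There are at most $2\delta\tau+\tau\le3\tau$ such vertices, which proves the claim.

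Take a simplicial vertex of $H[K]$, and let $Y$ be the set of its non-neighbors in $H[K]$. Then $|Y|\le\delta\tau$, and $K\setminus Y$ is a clique of $H$. For every $u\in Y$, replace $T_u$ by $T_u\cup T^*$. This makes $K$ a clique. By the claim, each new neighbor of $u$ is heavy or is one of its at most $\delta\tau$ non-neighbors in $Z$. So we have obtained a triangulation of $G_K$ by adding at most $\delta\tau(2\tau+\delta\tau)\le3\delta\tau^2$ edges to $H$.
\end{proof}

\section{Splitting an Instance}
\label{sec:split}

We split a graph at a set that approximates a central clique of an optimal triangulation. The candidates come from a greedy order $v_1,\dots,v_n$. In the graph induced by $V_i=V\setminus\{v_1,\dots,v_{i-1}\}$, let $v_i$ be a vertex whose neighborhood has the fewest non-edges. The $i$-th \df{candidate} is $P_i=N[v_i]\cap V_i$.

\begin{lemma}\label{lem:cand}
Let $H$ be a triangulation of $G$ of cost at most $\tau^2$. Then $\nu(P_i)\le\tau^2$ for all $i$, and every clique $X$ of $H$ satisfies $|X\setminus P_i|\le3\tau$ for some $i$.
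\end{lemma}
\begin{proof}
For a simplicial vertex of $H[V_i]$, all non-edges of $G$ in its neighborhood within $V_i$ are fill edges. This gives the first statement. If $X$ has no light vertex, any $i$ works. Otherwise, let $v_i$ be its first light vertex. Every vertex of $X\setminus P_i$ is heavy or is joined to $v_i$ by a fill edge.
\end{proof}

A linear program will supply a substitute for the missing vertices. Given $U\subseteq V$, we assign lengths $\xi_v\ge0$ to the vertices of $U$ and length $0$ to all others. For $r\in U$ and $v\in V$, let $d(r,v)$ be the minimum length, ends included, of an $r$--$v$ path whose vertices other than $v$ lie in $U$. It is $\infty$ if there is no such path. Write $(t)_+=\max\{t,0\}$.

We will minimize $\xi(U)=\sum_{v\in U}\xi_v$ subject to upper bounds on sums of terms $(1-d(r,a))_+$ or $(1-d(r,a)-d(r,b))_+$. This is a linear program of polynomial size: use one variable per term, and variables $d_{rv}$ with $d_{rr}\le\xi_r$ and $d_{rv}\le d_{ru}+\xi_v$ for all edges $uv$ with $u\in U$. Length $1$ on all of $U$ is always feasible. For rounding we use the vertex version of region growing~\cite{gvy96}, whose proof we include.

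\begin{lemma}\label{lem:grow}
In polynomial time, we can find $W\subseteq U$ with $|W|\le32\ln(n+1)\,\xi(U)$ such that, for every component $C$ of $G[U]-W$, we have $d(r,v)\le1/8$ for all $r\in C$ and $v\in C\cup(N(C)\setminus U)$.
\end{lemma}
\begin{proof}
If $\xi(U)=0$, take $W=\emptyset$. Otherwise, let $s=\xi(U)/n$. Choose a vertex in what remains of $G[U]$, and let $g(v)$ be the distance from it in that graph, ends included. Define
\[
B_\rho=\{v: g(v)\le\rho\}
\quad\text{and}\quad
W_\rho=\{v: g(v)-\xi_v\le\rho<g(v)\}.
\]
The set $B_\rho\cup W_\rho$ contains the chosen vertex and all remaining neighbors of $B_\rho$. The function $\mu(\rho)=s+\int_0^\rho|W_t|\,dt$ satisfies $s\le\mu(\rho)\le s+\xi(B_\rho\cup W_\rho)\le(n+1)s$. Hence the right derivative $|W_\rho|/\mu(\rho)$ of $\ln\mu$ is at most $8\ln(n+1)$ for some $\rho\in[0,1/16)$. For this radius,
\[
|W_\rho|\le8\ln(n+1)\,\bigl(s+\xi(B_\rho\cup W_\rho)\bigr).
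\]
There are only $O(n)$ different pairs $B_\rho,W_\rho$ to test. Add $W_\rho$ to $W$, remove $B_\rho\cup W_\rho$, and repeat. Summing over the at most $n$ rounds bounds $|W|$. Every component lies in one ball $B_\rho$, which bounds the distances.
\end{proof}

The procedure $\textsc{Split}(G,\tau,\delta)$ has four steps.
\begin{enumerate}
\item Reduce $G$ to a $\tau$-reduced graph $G^*$. The following steps refer to $G^*$.
\item For every candidate $P$, let $U=V\setminus P$ and minimize $\xi(U)$ subject to
\begin{equation}\label{eq:spread}
\sum_{ab}\bigl(1-d(r,a)-d(r,b)\bigr)_+\le\nu(G^*)/2
\qquad\text{for all }r\in U,
\end{equation}
where $ab$ ranges over the non-edges not inside $P$. Keep a candidate $P$ of minimum value, and compute $W$ by Lemma~\ref{lem:grow}.
\item Compute $K\subseteq P$ as in the proof of Lemma~\ref{lem:clique}. Let $D=W\cup(P\setminus K)$.
\item For every component $C$ of $G^*[U]-W$, output the \df{piece} $G^C$, the subgraph of $G^*_K$ induced by $C\cup(N(C)\cap K)$.
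\end{enumerate}
Let $q=|E(G^*_K)|-|E(G)|$. Given triangulations of the pieces, we glue them to the clique $K$ and make the vertices of $D$ adjacent to all others. By (c1), this is a triangulation of $G$. Its cost exceeds the total cost for the pieces by at most $q+n|D|$.

\begin{lemma}\label{lem:split}
For every $\tau$, the pieces have disjoint sets of non-edges and satisfy $\nu(G^C)\le\frac23\nu(G)$ and $\sum_C\gamma(G^C)\le\gamma(G)$. If $\fl(G)\le\tau^2$, then also
\[
|D|=O\bigl(\tau(\log n+1/\delta)\bigr)
\quad\text{and}\quad
q+\sum_C\fl(G^C)\le\fl(G)+3\delta\tau^2 .
\]
\end{lemma}
\begin{proof}
Every non-edge of $G^C$ has an end in $C$, so it belongs to no other piece. For $r\in C$, it contributes at least $3/4$ to~\eqref{eq:spread}, which bounds $\nu(G^C)$.

A maximum clique $Q$ of $G$ meets at most one component $C_0$, and $\gamma(G^{C_0})\le|V(G^{C_0})\setminus Q|$. Every other component satisfies $\gamma(G^C)\le|C|$. The sets on the right-hand sides are disjoint subsets of $V\setminus Q$, which bounds the sum.

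Now let $\fl(G)\le\tau^2$. Fix a model of an optimal triangulation of $G^*$. Removing an edge of $T$ leaves two \df{sides}. We say that a side \df{owns} a non-edge $ab$ of $G^*$ if it meets both $T_a$ and $T_b$ and contains one of them. No non-edge is owned by both sides of an edge. If a side owns more than half of the non-edges, direct the edge towards it. Since $T$ is a tree, some node $t$ has no outgoing edge. Let $X=\{v:t\in T_v\}$. By Lemma~\ref{lem:cand}, some candidate $P$ has $|X\setminus P|\le3\tau$.

We claim that length $1$ on $X\setminus P$ and $0$ elsewhere satisfies~\eqref{eq:spread} for this candidate. If $r\in X\setminus P$, all terms vanish. Otherwise, $T_r$ lies in a component $\Sigma$ of $T-t$. A term is nonzero only if $d(r,a)=d(r,b)=0$. The corresponding paths avoid $X$, except possibly for their last vertices, so $T_a$ and $T_b$ meet $\Sigma$. One of $a,b$ is outside $P$ and has length $0$. It is thus outside $X$, and its subtree lies in $\Sigma$. So $\Sigma$ owns $ab$, and the claim follows from the choice of $t$.

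Consequently, the candidate kept in Step~2 has value at most $3\tau$. It has at most $\tau^2$ non-edges by Lemma~\ref{lem:cand}, so Lemmas~\ref{lem:clique} and~\ref{lem:grow} bound $|D|$. Restricting an optimal triangulation of $G^*_K$ to the pieces shows that $\sum_C\fl(G^C)\le\fl(G^*_K)$. Each edge added in Step~1 lowers the optimum by one, and Lemma~\ref{lem:clique} gives the last inequality.
\end{proof}

With suitable parameters, a split costs $\tilde O(n\sqrt k)$ and increases the optimum by a factor of only $1+O(1/\log n)$. So we can keep splitting whenever this is affordable, and pass the remaining pieces to another algorithm.

\begin{theorem}\label{thm:boost}
Let $\mathcal B$ be a polynomial-time triangulation algorithm, and let $\mathcal B(F)$ be its cost on a graph $F$. There is a polynomial-time algorithm $\mathcal B^*$ with the following property. Let $\Phi(F)=\alpha\fl(F)+\beta\gamma(F)$ with $\alpha\ge1$ and $\beta\ge0$, and suppose that
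\begin{equation}\label{eq:either}
\min\bigl\{\mathcal B(F),\;n\sqrt{\fl(F)}\,\log^2n\bigr\}\le\Phi(F)
\end{equation}
for all graphs $F$ with at most $n$ vertices. Then $\mathcal B^*(G)=O(\Phi(G))$ for all graphs $G$ with $n$ vertices, where the hidden constant is absolute.
\end{theorem}
\begin{proof}
Let $h=\lceil2\log_{3/2}n\rceil$ and $\delta=1/(12h)$. A recursive call receives a graph $F$ and a bound $\bar\tau$; the first call receives $G$ and $2n$. If $F$ is chordal, the call returns it. Otherwise, it runs $\mathcal B$. In addition, for every power of two $\tau$ with $1\le\tau\le\bar\tau$, it runs $\textsc{Split}(F,\tau,\delta)$, solves the pieces recursively with the bound $2\tau$, and combines the results. It returns the cheapest triangulation found.

\emph{Running time.}
By Lemma~\ref{lem:split}, the recursion has depth at most $h$. Let $2^{e_1},2^{e_2},\dots$ be the values of $\tau$ on the way to a call. The numbers $e_i-i$ are non-increasing and lie in a range of $O(\log n)$ integers. Hence there are $2^{O(\log n)}$ such sequences. The graphs reached with the same sequence have disjoint sets of non-edges, so at most $n^2$ of them are not chordal. The number of calls is therefore polynomial.

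\emph{Cost.}
Let $\tau(F)\ge1$ be the smallest power of two whose square is at least $\fl(F)$. We show by induction on $j$ that a call with $\nu(F)<(3/2)^j$ and $\bar\tau\ge\tau(F)$ has cost at most $r_j\Phi(F)$, where
\[
r_j=(1+1/h)^j\,(1+jc/\log n)
\]
for an absolute constant $c$. This is clear if $F$ is chordal, which covers $j=0$, or if $\mathcal B(F)\le\Phi(F)$.

Otherwise, consider the split with $\tau=\tau(F)<2\sqrt{\fl(F)}$. By Lemma~\ref{lem:split} and~\eqref{eq:either}, we have $n|D|\le c\,\Phi(F)/\log n$. Since $3\delta\tau^2\le\fl(F)/h$ and $\alpha\ge1$, the lemma also gives
\[
q+\sum_C\Phi(F^C)\le(1+1/h)\,\Phi(F).
\]
Every piece has $\fl(F^C)\le2\fl(F)$ and hence $\tau(F^C)\le2\tau$, so the induction hypothesis applies to it. The cost is at most
\[
n|D|+q+r_{j-1}\sum_C\Phi(F^C)\le r_j\Phi(F).
\]
Finally, $\nu(G)<(3/2)^h$, $\tau(G)\le2n$, and $r_h=O(1)$.
\end{proof}

\section{Approximating the \MFI{} Problem}
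\label{sec:approx}

\paragraph{Graphs with a large clique.}
Splitting becomes expensive when many pieces share a large clique and have few other vertices. We handle such pieces directly.

\begin{lemma}\label{lem:base}
Let $G$ have at most $n$ vertices, and let $1\le p\le n$ be an integer. In polynomial time, we can find a triangulation of cost
\[
O\bigl(\gamma(G)^2+p\,\gamma(G)+\fl(G)\,n^2\log n/p^2\bigr).
\]
\end{lemma}
\begin{proof}
Let $I$ consist of the ends of a maximal set of pairwise disjoint non-edges. Then $Q=V\setminus I$ is a clique, and $|I|\le2\gamma(G)$. A vertex of $I$ has \df{level} $j$ if it has at least $(j-1)p$ and fewer than $jp$ neighbors in $Q$. There are at most $2n/p$ levels. For each $j$, let $U=U_j$ be the set of vertices of level at most $j$, and minimize $\xi(U_j)$ subject to
\begin{equation}\label{eq:level}
\sum_{v\in Q\setminus N(r)}\bigl(1-d(r,v)\bigr)_+\le2p
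\qquad\text{for all $r$ of level $j$.}
\end{equation}

We claim that the minimum is at most $2\fl(G)/p$. Fix a model of an optimal triangulation $H$, and root $T$ at a node common to the subtrees of $Q$. Give length $1$ to the vertices of $U_j$ with more than $p$ fill edges, and length $0$ to the others. If $r$ has length $1$, the sum in~\eqref{eq:level} vanishes. Otherwise, let $Y$ be the component of $r$ among the vertices of $U_j$ of length $0$. The sum counts the non-neighbors of $r$ in $N(Y)\cap Q$.

Choose $u\in Y$ such that $T_u$ contains the top node of $T(Y)$. The subtree of a vertex in $N(Y)\cap Q$ contains the root and meets $T(Y)$, so it contains this node, too. Thus all of $N(Y)\cap Q$ is adjacent to $u$ in $H$, and $|N(Y)\cap Q|<jp+p$. At least $(j-1)p$ of these vertices are neighbors of $r$, which proves the claim.

Round the solution for each $j$ to a set $W_j$ by Lemma~\ref{lem:grow}. The union $W$ of these sets has size $O(\fl(G)\,n\log n/p^2)$. Order $I\setminus W$ by increasing level, append $Q$, and triangulate $G-W$ by (c4). Then make the vertices of $W$ adjacent to all others.

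Consider a fill edge $rv$ with $r\in I\setminus W$ of level $j$ and $v\in Q$. By (c4), $v$ has a neighbor in the component of $r$ in $G[U_j]-W_j$. So $v$ contributes at least $7/8$ to~\eqref{eq:level}, and $r$ has at most $3p$ such edges. The total cost is at most $|I|^2+3p|I|+n|W|$.
\end{proof}

\paragraph{Large optima.}
Together with splitting, this gives a cost well below $n^2$ whenever the optimum is well below $n^2$.

\begin{theorem}\label{thm:dense}
A triangulation of cost $O(n^{4/3}k^{1/3}\log^{4/3}n)$ can be found in polynomial time.
\end{theorem}
\begin{proof}
Let $\mathcal B$ run the algorithm of Lemma~\ref{lem:base} for all $p\le n$ and return the best result. We run $\mathcal B^*$. For the analysis, assume $k\ge1$ and let $p=\lceil(kn\log^4n)^{1/3}\rceil$. If $p>n$, every triangulation meets the bound. Otherwise, let $\alpha=cn^2\log^4n/p^2$ and $\beta=cp$ for a large constant $c$.

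If $\gamma(F)\le p$, then $\mathcal B(F)\le\Phi(F)$ by Lemma~\ref{lem:base}. If $\gamma(F)>p$, then
\[
\Phi(F)\ge\fl(F)\,n^2\log^4n/p^2+p^2\ge n\sqrt{\fl(F)}\,\log^2n .
\]
So~\eqref{eq:either} holds, and the cost is $O(\alpha k+\beta n)=O(pn)$.
\end{proof}

\paragraph{General instances.}
Theorem~\ref{thm:core} turns any input into one for which this bound is useful.

\begin{theorem}\label{thm:k}
\MFI{} can be approximated within $O(k^{5/6}\log^{4/3}(k+1))$ in deterministic polynomial time.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:dense} to the graph $G'$ of Theorem~\ref{thm:core}, which has $O(k)$ vertices and optimum $O(k^{3/2})$. The resulting triangulation of $G$ has cost
\[
3k+O\bigl(k^{4/3}\cdot k^{1/2}\log^{4/3}(k+1)\bigr)=O\bigl(k^{11/6}\log^{4/3}(k+1)\bigr).
\]
Neither step needs to know $k$.
\end{proof}

This algorithm is best on small optima, whereas splitting is affordable on large ones. A second application of Theorem~\ref{thm:boost} combines the two.

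\begin{theorem}\label{thm:n}
\MFI{} can be approximated within $O(n^{5/8}\log^{7/4}n)$ in deterministic polynomial time.
\end{theorem}
\begin{proof}
Let $\mathcal B$ be the algorithm of Theorem~\ref{thm:k}. Let $F$ have at most $n$ vertices, and let $f=\fl(F)$. Since $\min\{s,t\}\le s^{3/8}t^{5/8}$, the left-hand side of~\eqref{eq:either} is
\[
O\Bigl(\bigl(f^{11/6}\log^{4/3}n\bigr)^{3/8}\bigl(nf^{1/2}\log^2n\bigr)^{5/8}\Bigr)
=O\bigl(f\,n^{5/8}\log^{7/4}n\bigr).
\]
So Theorem~\ref{thm:boost} applies with $\alpha=O(n^{5/8}\log^{7/4}n)$ and $\beta=0$.
\end{proof}

\section{Conclusion and Open Problems}

We used crossing formulas to lower the approximation ratio of \MFI{} from $O(\min\{k,n\})$ to $\tilde O(\min\{k^{5/6},n^{5/8}\})$. The gap to the known lower bounds is still large, and several questions remain:
\begin{enumerate}
\item Does \MFI{} admit a polylogarithmic ratio, or at least the ratio $n^\varepsilon$ for every $\varepsilon>0$?
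\item Can the input be reduced to $\tilde O(k)$ vertices so that the optimum stays $\tilde O(k)$?
\item Can the vertices removed in a split be put back more cheaply than by joining them to all others?
\end{enumerate}

The running times are polynomials of high degree, mainly because the recursion tries many values of $\tau$. The reduction of Theorem~\ref{thm:core}, in contrast, needs only graph searches and one maximum flow. It would be interesting to test it as a preprocessing step for the ordering heuristics used in sparse solvers.

\begin{thebibliography}{99}

\bibitem{akr93}
A.~Agrawal, P.~Klein, and R.~Ravi.
Cutting down on fill using nested dissection: Provably good elimination orderings.
In \emph{Graph Theory and Sparse Matrix Computation}. Springer, 1993.

\bibitem{almsz20}
A.~Agrawal, D.~Lokshtanov, P.~Misra, S.~Saurabh, and M.~Zehavi.
Polylogarithmic approximation algorithms for weighted-$\mathcal F$-deletion problems.
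\emph{ACM Trans. Algorithms}, 16(4), 2020.

\bibitem{berry06}
A.~Berry, J.-P. Bordat, P.~Heggernes, G.~Simonet, and Y.~Villanger.
A wide-range algorithm for minimal triangulation from an arbitrary ordering.
\emph{J. Algorithms}, 58(1), 2006.

\bibitem{bg93}
J.~F. Buss and J.~Goldsmith.
Nondeterminism within P.
\emph{SIAM J. Comput.}, 22(3), 1993.

\bibitem{cs20}
Y.~Cao and R.~B. Sandeep.
Minimum fill-in: Inapproximability and almost tight lower bounds.
\emph{Inf. Comput.}, 271, 2020.

\bibitem{enrs00}
G.~Even, J.~Naor, S.~Rao, and B.~Schieber.
Divide-and-conquer approximation algorithms via spreading metrics.
\emph{J. ACM}, 47(4), 2000.

\bibitem{fp13}
M.~Fink and S.~Pupyrev.
Metro-line crossing minimization: Hardness, approximations, and tractable cases.
In \emph{Graph Drawing}, 2013. arXiv:1306.2079.

\bibitem{gvy96}
N.~Garg, V.~V. Vazirani, and M.~Yannakakis.
Approximate max-flow min-(multi)cut theorems and their applications.
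\emph{SIAM J. Comput.}, 25(2), 1996.

\bibitem{golumbic}
M.~C. Golumbic.
\emph{Algorithmic Graph Theory and Perfect Graphs}.
Academic Press, 1980.

\bibitem{jp18}
B.~M.~P. Jansen and M.~Pilipczuk.
Approximation and kernelization for chordal vertex deletion.
\emph{SIAM J. Discrete Math.}, 32(3), 2018.

\bibitem{kst99}
H.~Kaplan, R.~Shamir, and R.~E. Tarjan.
Tractability of parameterized completion problems on chordal, strongly chordal, and proper interval graphs.
\emph{SIAM J. Comput.}, 28(5), 1999.

\bibitem{nss00}
A.~Natanzon, R.~Shamir, and R.~Sharan.
A polynomial approximation algorithm for the minimum fill-in problem.
\emph{SIAM J. Comput.}, 30(4), 2000. Preliminary version in STOC 1998.

\bibitem{rtl76}
D.~J. Rose, R.~E. Tarjan, and G.~S. Lueker.
Algorithmic aspects of vertex elimination on graphs.
\emph{SIAM J. Comput.}, 5(2), 1976.

\bibitem{wapl14}
Y.~Wu, P.~Austrin, T.~Pitassi, and D.~Liu.
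Inapproximability of treewidth and related problems.
\emph{J. Artif. Intell. Res.}, 49, 2014.

\bibitem{yannakakis81}
M.~Yannakakis.
Computing the minimum fill-in is NP-complete.
\emph{SIAM J. Algebraic Discrete Methods}, 2(1), 1981.

\end{thebibliography}

\end{document}
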